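\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\im}{Im}

\begin{document}

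\title[Griffiths groups of abelian threefolds]{Ceresa cycles in isogeny towers\\and Griffiths groups of abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Griffiths group of every abelian threefold over an algebraically closed field of characteristic zero has infinite rank. Nori and Bardelli had shown this for very general complex abelian threefolds; our result applies to all of them, in particular to those defined over $\bar\Q$. For any principally polarized threefold and any prime $\ell$, we show that the rank of the group generated by the Ceresa cycles of $\ell$-power isogenous Jacobians grows at least like a power of the degree of the isogenies.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an algebraically closed field of characteristic $0$ and let $X$ be a smooth projective variety over $\Omega$. The Griffiths group
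\[ \Griff^i(X):=\CH^i(X)_{\rm hom}\big/\CH^i(X)_{\rm alg} \]
is the group of homologically trivial cycles of codimension $i$ on $X$ modulo algebraic equivalence. It vanishes for divisors and for zero-cycles, so the first case of interest is that of curves on threefolds. Here Griffiths found elements of infinite order (\cite{Gri}), and Clemens proved that the rank is infinite for a very general quintic (\cite{Cle}).

On abelian varieties, the basic example is due to Ceresa (\cite{Cer}): if $C$ is a very general curve of genus at least $3$, embedded in its Jacobian, and $C^-$ is its image under $-1$, then $C-C^-$ has infinite order in the Griffiths group. An abelian threefold $A$ is isogenous to many Jacobians, and each of them contributes a cycle on $A$. Nori (\cite{Nor}) and Bardelli (\cite{Bar}) used these cycles to show that $\Griff^2(A)$ has infinite rank when $A$ is very general, and Totaro later proved that $\CH^2(A)/p$ is then infinite for all primes $p$ (\cite{Tot}). These arguments rely on monodromy over the moduli space, and say nothing about an abelian threefold given in advance.

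The problem for an individual $A$ is of an arithmetic nature. Harris (\cite{Har}) and Bloch (\cite{Bl2}) proved non-triviality results for the Jacobian of the Fermat quartic, and Bloch related the rank of the Griffiths group over a number field, conjecturally, to the order of vanishing of an $L$-function. Triple products of elliptic curves were studied from this point of view by Buhler, Schoen and Top (\cite{BST}). For the cube of the Fermat cubic over $\bar\Q$, infinite generation modulo $p$ was established by Schoen for $p\equiv1\pmod3$ (\cite{Sc2}) and by Scavia for all $p>5$ (\cite{Sca}). More recently, Gao--Zhang (\cite{GZ}) and Kerr--Tayou (\cite{KT}) obtained strong restrictions on the locus of curves whose Ceresa cycle is torsion; these results concern one cycle at a time. As far as we know, the question of whether $\Griff^2(A)$ has infinite rank for \emph{every} abelian threefold has remained open.

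In this article we answer that question in the affirmative, in a quantitative form. Let $A$ be a principally polarized abelian threefold over $\Omega$ and let $\ell$ be a prime number. Consider the isogenies $\varphi:\Jac(C)\to A$, with $C$ a smooth curve of genus $3$, that pull the polarization of $A$ back to a multiple of the canonical one. For $n\geq0$ write
\[ \mathcal C_n(A)\subset\Griff^2(A)\otimes\Q \]
for the subspace spanned by the classes $\varphi_*(C-C^-)$ with $\deg(\varphi)\mid\ell^n$.

\begin{theorem} \label{intro-thm}
Let $\Omega$ be an algebraically closed field of characteristic $0$ and let $A$ be an abelian threefold over $\Omega$.
\begin{enumerate}
\item The $\Q$-vector space $\Griff^2(A)\otimes\Q$ has infinite dimension.
\item Suppose that $A$ is principally polarized. For every prime $\ell$ there is $\delta>0$ such that $\dim_\Q\mathcal C_n(A)\geq\ell^{\delta n}$ for all large $n$.
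\end{enumerate}
\end{theorem}

No condition is imposed on the endomorphisms of $A$ or on its field of definition. The number of cycles spanning $\mathcal C_n(A)$ is bounded by a power of $\ell^n$, so part (2) is optimal apart from the value of $\delta$. Theorem \ref{intro-thm} is contained in Theorem \ref{rank-thm} and Corollary \ref{main-coro} below. There we also treat varieties that map onto an abelian threefold, and threefolds of positive geometric genus that are dominated by one.

The lower bound for the rank is deduced from a statement about the Galois action (Theorem \ref{moving-thm}): Ceresa cycles high in the tower are moved by Galois elements that are $\ell$-adically close to the identity. To prove this, we use rational points of a Mumford--Tate group to construct two Galois conjugate sequences of Jacobians that approach a cusp of the moduli space at different speeds. Along each sequence the Abel--Jacobi invariant is a polynomial plus an exponentially small term. A finite difference removes the polynomials and leaves a point that is non-zero, but too small to be torsion of bounded order. The idea of playing small Abel--Jacobi invariants against a Galois-theoretic bound for torsion, and of deriving independence from the Galois action, comes from Schoen's work on CM cycles (\cite{Sc1}); it was applied to generalized Heegner cycles by Bertolini, Darmon, Lilienfeldt and Prasanna (\cite{BDLP}). In those papers the Galois action is described by the theory of complex multiplication, for which we need a substitute.

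\subsubsection*{Notation and conventions}
If $\Lambda$ is a lattice then $\Lambda_\ell:=\Lambda\otimes\Z_\ell$. A sublattice of $\Lambda$ of $\ell$-power index is determined by its closure in $\Lambda_\ell$. For $\tau$ in the Siegel upper half space of degree $3$ we set
\[ B_\tau:=\C^3/(\Z^3+\tau\Z^3),\qquad\omega_\tau:=dz_1\wedge dz_2\wedge dz_3, \]
and we identify $H_1(B_\tau,\Z)$ with $\Z^6$ by means of the columns of the matrix $(1,\tau)$. Thus $H_3(B_\tau,\C)=\bigwedge^3\C^6$, and the period of $\omega_\tau$ over a fixed vector of this space is a polynomial in $\tau$.

\section{Ceresa cycles and Galois representations} \label{galois-sec}

Until the end of \S\ref{moving-subsec} we fix a prime $\ell$, a finitely generated subfield $k$ of $\C$ with algebraic closure $\bar k\subset\C$, and a principally polarized abelian threefold $A$ over $k$. We also fix a correspondence $\Pi\in\CH^3(A\times A)$ such that $\Pi^*$ is non-zero on the line $H^{3,0}(A)$; for Theorem \ref{intro-thm} the diagonal suffices.

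Put $G_k:=\Gal(\bar k/k)$, $H:=H_1(A(\C),\Z)$ and $V:=H\otimes\Q$. Let $\psi$ be the unimodular alternating form on $H$ given by the polarization, with its sign chosen so that $\psi(x,iy)$ is a scalar product on $V_\R$. Lengths and covolumes in $V$ refer to this scalar product.

\subsection{Abel--Jacobi maps}

The intermediate Jacobian of $A$ is the compact complex torus
\[ J:=\bigl(F^2H^3(A(\C),\C)\bigr)^\vee\big/H_3(A(\C),\Z), \]
which is a quotient of $H_3(A(\C),\C)$. Let $\AJ$ be the Abel--Jacobi map from homologically trivial $1$-cycles to $J$; it is compatible with correspondences. Let $J_0\subset J$ be the largest complex subtorus whose Lie algebra annihilates $H^{3,0}(A)$, and set $J_\tr:=J/J_0$. Algebraically trivial cycles are sent into $J_0$ (\cite[\S12.2]{Voi}), so we obtain a homomorphism
\[ \Phi:\Griff^2(A_{\bar k})\longrightarrow J_\tr. \]
Fix a generator $\omega$ of $H^{3,0}(A)$.

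\begin{lemma} \label{discrete-lemma}
Let $N\geq1$. If $v\in H_3(A(\C),\C)$ is sufficiently close to $0$ and its image in $J_\tr$ is killed by $N$, then $\int_v\omega=0$.
\end{lemma}

\begin{proof}
The preimage of $J_\tr[N]$ in the Lie algebra of $J_\tr$ is discrete, so $v$ maps to $0$ in this Lie algebra. The functional $v\mapsto\int_v\omega$ factors through it, by definition of $J_0$.
\end{proof}

\subsection{Galois representations}

The action on the torsion points of $A$ gives representations $\rho:G_k\to\GSp(H\otimes\hat\Z)$ and $\rho_\ell:G_k\to\GSp(H_\ell)$.

\begin{proposition} \label{image-prop}
\begin{enumerate}
\item There is an integer $c\geq1$ such that $\rho(G_k)$ contains the scalar $m^c$ for every $m\in\hat\Z^\times$.
\item There are a connected reductive $\Q$-subgroup $G\subset\GSp(V)$ that stabilizes no Lagrangian subspace of $V$ and an open pro-$\ell$ subgroup $U$ of $G(\Q_\ell)$ such that $U\subset\rho_\ell(G_k)$.
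\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $k$ is a number field. Then (1) is a theorem of Serre (see \cite[Th\'eor\`eme 3]{Win}). In (2) let $G$ be the Mumford--Tate group of $A$. The group $G(\R)$ contains multiplication by $i$, which preserves no Lagrangian subspace because $\psi(x,ix)>0$ for $x\neq0$. The Mumford--Tate conjecture is known in dimension at most $3$ (see \cite{Moo} for references, and \cite{Com} for products). In other words, $G_{\Q_\ell}$ is the identity component of the Zariski closure of $\rho_\ell(G_k)$. By \cite{Bog}, $\rho_\ell(G_k)$ is open in the $\Q_\ell$-points of its Zariski closure, and (2) follows.

In general, extend $A$ to a principally polarized abelian scheme over a smooth connected $\Q$-variety $S$ with function field $k$. Join the point of $S(\C)$ given by $k\subset\C$ to an algebraic point $s$ by a path. This identifies $(H,\psi)$ with the homology of the fiber $A_s$. Since $G_k$ surjects onto the \'etale fundamental group of $S$, the group $\rho(G_k)$ then contains the image of the Galois representation of $A_s$. Both assertions for $A$ follow from those for $A_s$.
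\end{proof}

\subsection{Ceresa cycles}

Let $\mathcal L$ be the set of sublattices $\Lambda\subset H$ of $\ell$-power index such that $\psi|_\Lambda$ is a positive multiple of a unimodular form and the resulting principally polarized abelian variety $V_\R/\Lambda$ is the Jacobian of a smooth curve $C$. The curve $C$ and the natural isogeny $\varphi:V_\R/\Lambda\to A$ are defined over $\bar k$. For $\Lambda\in\mathcal L$ set
\[ z(\Lambda):=\Pi_*\varphi_*(C-C^-)\in\Griff^2(A_{\bar k}). \]
By Torelli's theorem, the image of $C$ in $V_\R/\Lambda$ is determined up to translation and multiplication by $-1$. Hence $z(\Lambda)$ is well defined up to sign.

The group $G_k$ acts via $\rho_\ell$ on the sublattices of $H$ of $\ell$-power index. The conjugate of $\varphi$ by $\sigma\in G_k$ is the isogeny attached to $\sigma\Lambda$, so $\mathcal L$ is stable under $G_k$ and
\begin{equation} \label{conj-eq}
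\sigma z(\Lambda)=\pm z(\sigma\Lambda).
\end{equation}

\subsection{A bound for torsion classes}

Denote by $\mathcal Z$ the subgroup of $\Griff^2(A_{\bar k})$ generated by the $z(\Lambda)$ with $\Lambda\in\mathcal L$.

\begin{proposition} \label{torsion-prop}
There is an integer $N\geq1$ such that $N\Phi(z)=0$ for every torsion element $z$ of $\mathcal Z$.
\end{proposition}

\begin{proof}
We use Bloch's map
\[ \CH^2(A_{\bar k})_{\rm tors}\longrightarrow H^3_{\text{\'et}}\bigl(A_{\bar k},\Q/\Z(2)\bigr)\simeq J_{\rm tors}. \]
It is $G_k$-equivariant, and on homologically trivial torsion cycles it agrees with $\AJ$ up to sign (\cite[Proposition 3.7]{Bl1}; see also the appendix to \cite{ACV}).

Since $\CH^2(A_{\bar k})_{\rm alg}$ is divisible, $z$ is represented by a torsion element $Z$ of $\CH^2(A_{\bar k})_{\rm hom}$. Let $m\in\hat\Z^\times$ and choose $\sigma\in G_k$ with $\rho(\sigma)=m^c$. By \eqref{conj-eq}, $\sigma^2$ acts trivially on $\mathcal Z$, so $\sigma^2Z-Z$ is algebraically trivial. On the other hand, $\sigma$ acts on $H^1_{\text{\'et}}$ as $m^{-c}$ and, by the Weil pairing, on $\hat\Z(1)$ as $m^{2c}$. It therefore acts on the target of Bloch's map as $m^c$. It follows that $(m^{2c}-1)\AJ(Z)\in J_0$, that is, $(m^{2c}-1)\Phi(z)=0$.

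Thus the order of $\Phi(z)$ is an integer $d$ such that $(\Z/d\Z)^\times$ is killed by $2c$. There are only finitely many such $d$.
\end{proof}

\section{Abel--Jacobi invariants near a cusp}

This section does not involve $A$. We study the Ceresa cycles of the Jacobians $B_\tau$ for $\tau$ with large imaginary part.

\subsection{The tetrahedral degeneration}

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\Z^3$ and let $v_1,\dots,v_6$ be the column vectors $\epsilon_i$ and $\epsilon_i-\epsilon_j$ with $i<j$. The matrices $S_e:=v_e\,{}^tv_e$ form a basis of the group of integral symmetric $3\times3$ matrices. For a symmetric complex matrix $\tau$ write
\[ \tau=\sum_{e=1}^6x_eS_e,\qquad q(\tau):=\bigl(e^{2\pi ix_1},\dots,e^{2\pi ix_6}\bigr). \]

Let $C_0$ be the stable curve of genus $3$ formed by four lines in general position in the plane. Its dual graph is a tetrahedron. Consider an algebraic versal deformation of $C_0$, equipped with a section through its smooth locus, and local coordinates $t_1,\dots,t_6$ on the base such that the $e$-th node persists along $t_e=0$. The six vanishing cycles span a primitive Lagrangian sublattice of the homology of a nearby smooth fiber. In the basis dual to three faces of the tetrahedron, they are the vectors $\pm v_e$. By the Picard--Lefschetz formula and the nilpotent orbit theorem (\cite{Sch}), the period matrix of the fiber, normalized on this basis, has the form
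\[ \tau=\sum_{e=1}^6\Bigl(\frac{\log t_e}{2\pi i}+h_e(t)\Bigr)S_e \]
with $h_e$ holomorphic at $0$. So the components $t_ee^{2\pi ih_e(t)}$ of $q(\tau)$ are again local coordinates. Consequently, for $y_0$ large the domain
\[ \mathcal D:=\bigl\{\tau\mid\im(x_e)>y_0\text{ for all }e\bigr\} \]
is the universal cover of the locus of smooth curves in a small polydisc, and $B_\tau$ is the Jacobian of a smooth pointed curve $C_\tau$ for every $\tau\in\mathcal D$. We increase $y_0$ whenever necessary.

\subsection{The $q$-expansion}

\begin{proposition} \label{expansion-prop}
The Abel--Jacobi invariant of $C_\tau-C_\tau^-$, for $\tau\in\mathcal D$, is the image of a vector $u_0(\tau)+u_1(\tau)\in\bigwedge^3\C^6$ with the following properties.
\begin{enumerate}
\item $u_0$ is a polynomial in $\tau$.
\item $u_1$ is a polynomial in $\tau$ whose coefficients are convergent power series in $q(\tau)$ without constant term.
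\item $\int_{u_1(\tau)}\omega_\tau=f(q(\tau))$, where $f$ is a non-zero convergent power series with $f(0)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The normal function of an algebraic family of homologically trivial cycles is admissible (\cite{Sai}). In our case it corresponds to an admissible variation of mixed Hodge structure $\mathcal E$ that is an extension of $\Z(0)$ by $H_3(B_\tau,\Z)(-1)$. Its local monodromy is unipotent. By \cite[Proposition 1.11.3]{Kas}, the Hodge filtration extends to Deligne's canonical extension of $\mathcal E$ in such a way that the bigraded pieces for the Hodge and weight filtrations are locally free. In particular, near $q=0$ this extension has a holomorphic section $e_F$ that lies in $F^0$ and lifts $1\in\Z(0)$. In a flat frame over $\mathcal D$, the coordinates of $e_F$ are polynomials in $\tau$ with coefficients holomorphic in $q$. If $e_\Z$ is a flat integral lift of $1$ then, up to a sign convention, $u:=e_F-e_\Z$ represents the Abel--Jacobi invariant. Separating the constant terms of its coefficients gives $u=u_0+u_1$ as in (1) and (2).

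Put $F(\tau):=\int_{u(\tau)}\omega_\tau$. There is a unique expansion
\[ F(\tau)=\sum_{m\in\Z_{\geq0}^6}P_m(\tau)\,q(\tau)^m \]
with polynomials $P_m$ of bounded degree, and $P_0(\tau)=\int_{u_0(\tau)}\omega_\tau$. Replacing $\tau$ with $\tau+S_e$ changes neither the pointed curve nor the form $\omega_\tau$. Hence $F(\tau+S_e)-F(\tau)$ is the period of $\omega_\tau$ over a fixed integral class, which is a polynomial in $\tau$. For $m\neq0$ the polynomial $P_m$ is therefore invariant under translation by every $S_e$, so it is constant. This gives the series $f$.

It remains to prove that $f\neq0$. Let $\mathcal T_{3,1}$ and $\mathcal T_3$ be the Teichm\"uller spaces of pointed and unpointed curves of genus $3$. Since $\mathcal T_{3,1}$ is simply connected, the integral of the normalized $3$-form over a chain bounding $C-C^-$ has a single-valued holomorphic determination $\tilde F$ on it. We may choose $\tilde F$ so that it restricts to $F$ along a lift $\mathcal D\to\mathcal T_{3,1}$. When the base point moves, $C$ and $C^-$ sweep out chains contained in complex surfaces, on which holomorphic $3$-forms vanish. So $\tilde F$ descends to $\mathcal T_3$, in which $\mathcal D$ has open image.

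If $f=0$ then $\tilde F=P_0(\tau)$ everywhere by analytic continuation, so $\tilde F$ is invariant under the pointed Torelli group. However, an element of this group changes the bounding chain by twice its image under the Johnson homomorphism (\cite[\S6]{Hai}), and this homomorphism is onto $\bigwedge^3\Z^6$ (\cite{Joh}). Since $\omega_\tau$ has a non-zero period, we have reached a contradiction.
\end{proof}

\subsection{Good lattices} \label{good-subsec}

Write $f=\sum_mf_mq^m$. Let $\mathcal Y$ be the set of matrices $Y=\sum_ey_eS_e$ of determinant $1$ such that all $y_e$ are positive and the minimum of $m\cdot y$ over the $m$ with $f_m\neq0$ is attained exactly once. Locally in $y$ only finitely many $m$ compete for this minimum. Hence $\mathcal Y$ is open in the space $\mathcal P$ of positive definite symmetric matrices of determinant $1$, and the minimizing exponent is locally constant on $\mathcal Y$.

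We identify $\mathcal X:=\mathcal P/\GL_3(\Z)$ with the space of similarity classes of euclidean lattices of rank $3$, by sending a lattice to its rescaled \emph{inverse} Gram matrix. Give $\mathcal X$ its invariant probability measure. By Selling's reduction theory (\cite{CS}), every element of $\mathcal P$ is equivalent to a matrix $\sum_ey_eS_e$ with all $y_e\geq0$. Those among these matrices that are not in $\mathcal Y$ lie on countably many hyperplanes, so the image of $\mathcal Y$ in $\mathcal X$ has measure $1$. We can thus fix an open set $\mathcal K$, with compact closure in $\mathcal Y$, whose image in $\mathcal X$ has measure greater than $1/2$.

\begin{definition}
A basis of a euclidean lattice $L$ of rank $3$ is \emph{good} if its inverse Gram matrix lies in $s\mathcal K$ for some $s>0$; necessarily $s=\covol(L)^{-2/3}$. The lattice $L$ is \emph{good} if it has a good basis.
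\end{definition}

\begin{lemma} \label{estimate-lemma}
There is a constant $\kappa>1$ such that, if $s\geq\kappa$ and $\im(\tau)\in s\mathcal K$, then $\tau\in\mathcal D$, every component of $q(\tau)$ has absolute value at most $e^{-s/\kappa}$, and
\[ e^{-\kappa s}\leq\bigl|f(q(\tau))\bigr|\leq e^{-s/\kappa}. \]
\end{lemma}

\begin{proof}
On the closure of $\mathcal K$ the coordinates $y_e$ are bounded above and away from $0$, the minimizing exponent $m_0\neq0$ takes finitely many values, and $m\cdot y-m_0\cdot y$ is bounded away from $0$ for the other exponents $m$ occurring in $f$. Hence
\[ \bigl|f(q(\tau))\bigr|=|f_{m_0}|\,e^{-2\pi s\,m_0\cdot y}\bigl(1+o(1)\bigr)\qquad(s\to\infty), \]
uniformly in $\tau$. All the assertions follow.
\end{proof}

\section{Isogeny towers and ranks of Griffiths groups}

We return to the setting of Section \ref{galois-sec}. After three preparatory steps, we compare the Ceresa cycles along two conjugate sequences of lattices and deduce our results on ranks.

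\subsection{Lattices attached to a Lagrangian subspace} \label{tower-subsec}

Let $W\subset V$ be a Lagrangian subspace and let $L$ be a sublattice of $H\cap W$ of index $\ell^a$. For a power $T$ of $\ell$ with $T\geq\ell^{2a}$ define
\begin{equation} \label{lattice-eq}
\Lambda(L,T):=L+\bigl\{x\in\ell^{-a}TH\mid\psi(L,x)\subset T\Z\bigr\}.
\end{equation}

\begin{lemma} \label{period-lemma}
Any basis $a_1,a_2,a_3$ of $L$ extends to a symplectic basis $a_1,a_2,a_3,b_1,b_2,b_3$ of $V$ with the following properties.
\begin{enumerate}
\item For every $T$ as above, the $a_i$ and the $Tb_i$ form a basis of $\Lambda(L,T)$. This lattice has index $T^3$ in $H$.
\item Define $\tau$ by $b_j=\sum_i\tau_{ij}a_i$ in the complex vector space $V_\R$. Then $\im(\tau)$ is the inverse Gram matrix of the $a_i$, and the real parts of the $\tau_{ij}$ lie in $[0,1]$.
\end{enumerate}
In particular, $V_\R/\Lambda(L,T)$, polarized by $\psi/T$, is isomorphic to $B_{T\tau}$.
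\end{lemma}

\begin{proof}
Write $H=(H\cap W)\oplus H'$ with $H'$ isotropic, and let $b_1,b_2,b_3$ be the basis of $H'\otimes\Q$ dual to the $a_i$. Then $b_i\in\ell^{-a}H'$, so the second summand in \eqref{lattice-eq} is the direct sum of $\ell^{-a}T(H\cap W)$ and the span of the $Tb_i$. The first of these is contained in $L$. This gives the basis in (1), and the index is $T^3$ because $\psi$ is unimodular on $H$.

Since $W$ is isotropic, we have $\delta_{hj}=\psi(a_h,b_j)=\sum_l\psi(a_h,ia_l)\im(\tau_{lj})$, which is the first claim in (2). Adding to the $b_j$ suitable integral combinations of the $a_i$ changes $\tau$ by an arbitrary integral symmetric matrix and preserves (1). This gives the second claim.
\end{proof}

\subsection{Simultaneous choice of good sublattices}

For a euclidean lattice $L$ of rank $3$ let $\nu(L)$ be the ratio $\lambda_3/\lambda_1$ of its last and first successive minima. An isomorphism $\gamma:L_\ell\to L'_\ell$ induces an index-preserving bijection, also denoted by $\gamma$, between the sublattices of $\ell$-power index of $L$ and those of $L'$.

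\begin{proposition} \label{shape-prop}
Let $L,L'$ be euclidean lattices of rank $3$ with $\nu(L),\nu(L')\leq\nu$, and let $\gamma:L_\ell\to L'_\ell$ be an isomorphism. There is a sublattice $L_1\subset L$ of $\ell$-power index $O(\nu^5)$ such that $L_1$ and $\gamma L_1$ are both good. The implied constant depends only on $\ell$ and $\mathcal K$.
\end{proposition}

\begin{proof}
We first move both lattices into a fixed compact subset of $\mathcal X$. Let $n$ be the least power of $\ell$ with $n\geq\nu^5$, and choose $L_0\subset L$ uniformly at random among the sublattices with quotient $\Z/n\Z$. A vector in $\ell^iL\smallsetminus\ell^{i+1}L$ belongs to $L_0$ with probability at most $\ell^i/n$. With $v:=\covol(L)$, the number of vectors of $L$ of length at most $R$ is $O\bigl((R^3+\lambda_3^3)/v\bigr)$. So the expected number of non-zero vectors of $L_0$ of length at most $R$ is
\[ \ll\sum_{1\leq\ell^i\leq R/\lambda_1}\frac{\ell^i}{n}\cdot\frac{R^3\ell^{-3i}+\lambda_3^3}{v}\ll\frac{R^3}{nv}+\frac{R\lambda_3^3}{\lambda_1nv}. \]
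Take $R=\eta(nv)^{1/3}$ with $0<\eta<1$. Since $v\gg\lambda_1^3$, the last expression is $O(\eta^3+\eta\nu^3n^{-2/3})$, hence $O(\eta)$. For a suitable absolute constant $\eta$ the expectation is less than $1/2$. The same holds for $\gamma L_0$, which is uniformly distributed among the corresponding sublattices of $L'$. By Mahler's criterion, there is thus an $L_0$ such that $L_0$ and $\gamma L_0$ lie in a compact set $\mathcal X_0\subset\mathcal X$ that is independent of the data.

Next we use the equidistribution of Hecke points (\cite{COU}): the sublattices with quotient $\Z/\ell^b\Z$ of a fixed lattice become equidistributed in $\mathcal X$ as $b\to\infty$. Good lattices form an open set of measure greater than $1/2$. Hence for every pair of lattices there is a $b$ such that, in each of the two, more than half of these sublattices are good. The same $b$ works for all nearby pairs, so $b$ can be taken bounded on $\mathcal X_0\times\mathcal X_0$. Apply this to $(L_0,\gamma L_0)$. By the pigeonhole principle, some $L_1\subset L_0$ of index $\ell^b$ is good together with $\gamma L_1$.
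\end{proof}

\subsection{Rational elements in the image of Galois}

Fix a Lagrangian subspace $W\subset V$, and let $G$ and $U$ be as in Proposition \ref{image-prop}. From now on, implied constants may depend on all the fixed data, but not on the integer $j$.

\begin{lemma} \label{gamma-lemma}
For every large $j$ there is $\sigma_j\in G_k$ such that
\begin{enumerate}
\item $\rho_\ell(\sigma_j)\in U$, and $\gamma_j:=\rho_\ell(\sigma_j)^{2\ell^j}$ belongs to $G(\Q)$;
\item $H\cap\gamma_jW$ contains three independent vectors of length at most $\ell^{O(j)}$;
\item $\covol(H\cap\gamma_jW)\to\infty$ as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
A connected reductive $\Q$-group is unirational. After translating, we obtain a dominant rational map from an affine space to $G$ that is defined at $0$ and sends $0$ to $1$. Since $G$ does not stabilize $W$, restriction to a suitable rational line through $0$ yields a rational map $\beta:\mathbb A^1\dashrightarrow G$ over $\Q$ such that $\beta(0)=1$ and $x\mapsto\beta(x)W$ is not constant.

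Set $\gamma_j:=\beta(\ell^{j+j_0})$, where $j_0$ is a large constant. Then $\log\gamma_j$ is divisible by $\ell^{j+j_0-O(1)}$, so $\exp\bigl(\log(\gamma_j)/2\ell^j\bigr)$ lies in $U$. Any preimage $\sigma_j$ of this element satisfies (1). The numerators and denominators of the entries of $\gamma_j$ are at most $\ell^{O(j)}$, which gives (2). Finally, the sequence $\gamma_jW$ takes each value only finitely often, while $H$ has only finitely many sublattices of rank $3$ and bounded covolume. This proves (3).
\end{proof}

\subsection{Results on the Galois action} \label{moving-subsec}

\begin{theorem} \label{moving-thm}
For every large $j$ there is a lattice $\Lambda\in\mathcal L$, of index at most $\ell^{O(j)}$ in $H$, such that
\[ \sigma_j^{2\ell^j}z(\Lambda)-z(\Lambda) \]
has infinite order in $\Griff^2(A_{\bar k})$.
\end{theorem}

\begin{proof}
Write $\sigma:=\sigma_j^{2\ell^j}$, $\gamma:=\gamma_j$ and $W':=\gamma W$. The subspace $W'$ is rational and Lagrangian, and $\gamma=\rho_\ell(\sigma)$ maps $(H\cap W)_\ell$ onto $(H\cap W')_\ell$. By Lemma \ref{gamma-lemma} we have $\nu(H\cap W')\leq\ell^{O(j)}$. Proposition \ref{shape-prop} then provides good sublattices
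\[ L\subset H\cap W,\qquad L'\subset H\cap W' \]
of the same index $\ell^a\leq\ell^{O(j)}$ with $\gamma L_\ell=L'_\ell$. Choose good bases $(a_i)$ of $L$ and $(a_i')$ of $L'$, and let $\tau$ and $\tau'$ be the matrices given by Lemma \ref{period-lemma}. Then
\[ \im(\tau)\in s\mathcal K,\quad\im(\tau')\in s'\mathcal K,\qquad\text{where }s:=\covol(L)^{-2/3},\quad s':=\covol(L')^{-2/3}. \]
Here $s$ is bounded above and $s'\geq\ell^{-O(j)}$. Moreover, $s/s'\to\infty$ by Lemma \ref{gamma-lemma}, so we may assume that
\begin{equation} \label{ratio-eq}
s\geq2\kappa^2s'.
\end{equation}

Fix, independently of $j$, an integer $r>\deg(u_0)+3$ and a power $Q\geq2\kappa^2$ of $\ell$. Let $M$ be the least power of $\ell$ with $M\geq\max\{\ell^j,\ell^{2a},s'^{-2}\}$, and let $T$ range over the $2r+1$ numbers $M,MQ,\dots,MQ^{2r}$. Note that $T\leq\ell^{O(j)}$ and $s'T\geq T^{1/2}$. By Lemma \ref{estimate-lemma}, for large $j$ both $T\tau$ and $T\tau'$ lie in $\mathcal D$. Hence $\Lambda(L,T)$ and $\Lambda(L',T)$ belong to $\mathcal L$. Let $z_T$ and $z'_T$ be the corresponding classes, with the signs determined by the curves $C_{T\tau}$ and $C_{T\tau'}$.

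The element $\gamma$ preserves $H_\ell$ and multiplies $\psi$ by an $\ell$-adic unit. So formula \eqref{lattice-eq} shows that $\sigma\Lambda(L,T)=\Lambda(L',T)$, and \eqref{conj-eq} gives $\sigma z_T=\varepsilon_Tz'_T$ with $\varepsilon_T=\pm1$. Suppose, for a contradiction, that $\sigma z_T-z_T$ is torsion for all $2r+1$ values of $T$. By Proposition \ref{torsion-prop},
\begin{equation} \label{torsion-eq}
N\Phi(z_T-\varepsilon_Tz'_T)=0.
\end{equation}

We now compute these Abel--Jacobi invariants. Let $\varphi_T:B_{T\tau}\to A$ be the isogeny attached to $\Lambda(L,T)$. On $H_1$ it sends the standard basis of $\Z^6$ to the vectors $a_i$ and $Tb_i$, so on $H_3$ it is a polynomial in $T$ of degree at most $3$. By Proposition \ref{expansion-prop}, $\Phi(z_T)$ is the image of $P(T)+E(T)\in H_3(A(\C),\C)$, where
\[ P(T):=\Pi_*\varphi_{T*}u_0(T\tau),\qquad E(T):=\Pi_*\varphi_{T*}u_1(T\tau). \]
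The function $P$ is a polynomial in $T$ of degree less than $r$. Define $P'$ and $E'$ in the same way for $z'_T$. The matrices $\tau,\tau'$ are bounded and the $a_i,a'_i$ have length $O(s'^{-1/2})$, so the matrices of our isogenies on homology have entries at most $T^{O(1)}$. Part (2) of Proposition \ref{expansion-prop} and Lemma \ref{estimate-lemma} therefore yield
\begin{equation} \label{small-eq}
\|E(T)\|+\|E'(T)\|\leq T^{O(1)}e^{-\sqrt T/\kappa}.
\end{equation}

On universal covers, $\varphi_T$ sends the standard basis of $\C^3$ to $a_1,a_2,a_3$. Hence $\varphi_T^*\Pi^*\omega=\alpha\,\omega_{T\tau}$ with $\alpha:=(\Pi^*\omega)(a_1,a_2,a_3)$, a number that does not depend on $T$. Define $\alpha'$ likewise. Part (3) of Proposition \ref{expansion-prop} gives
\begin{equation} \label{period-eq}
\int_{E(T)}\omega=\alpha f\bigl(q(T\tau)\bigr),\qquad\int_{E'(T)}\omega=\alpha'f\bigl(q(T\tau')\bigr).
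\end{equation}
On a Lagrangian subspace the hermitian form of the polarization agrees with the scalar product. So $|\alpha|$ and $|\alpha'|$ are the same multiple of $\covol(L)$ and $\covol(L')$, respectively, and the factor is non-zero because $\Pi^*\omega\neq0$. In particular, $0<|\alpha|\leq|\alpha'|$.

Choose $r+1$ values $T_0<\dots<T_r$ of $T$ for which $\varepsilon_T$ takes the same value $\varepsilon$. By Vandermonde's determinant, there are integers $c_0,\dots,c_r$, all non-zero, such that
\[ \sum_{i=0}^rc_i(T_i/M)^d=0\qquad\text{for }0\leq d<r. \]
The ratios $T_i/M$ lie in a fixed finite set, so the $c_i$ can be taken bounded independently of $j$. These coefficients annihilate $P$ and $P'$. It follows from \eqref{torsion-eq} that the image in $J_\tr$ of
\[ v:=\sum_{i=0}^rc_i\bigl(E(T_i)-\varepsilon E'(T_i)\bigr) \]
is killed by $N$. By \eqref{small-eq}, $v$ is arbitrarily small for large $j$. Lemma \ref{discrete-lemma} and \eqref{period-eq} then give
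\begin{equation} \label{zero-eq}
\sum_{i=0}^rc_i\Bigl(\alpha f\bigl(q(T_i\tau)\bigr)-\varepsilon\alpha'f\bigl(q(T_i\tau')\bigr)\Bigr)=0.
\end{equation}

Put $t:=s'T_0$. By Lemma \ref{estimate-lemma}, the term of \eqref{zero-eq} involving $T_0\tau'$ has absolute value at least $|\alpha'|e^{-\kappa t}$. By \eqref{ratio-eq} and the choice of $Q$, every other matrix occurring in \eqref{zero-eq} has imaginary part in $t'\mathcal K$ for some $t'\geq2\kappa^2t$. So the remaining terms add up to $O\bigl(|\alpha'|e^{-2\kappa t}\bigr)$. Since $t\geq\ell^{j/2}$, equality \eqref{zero-eq} is impossible for large $j$.
\end{proof}

\subsection{Results on the rank}

Let $\Omega$ be any algebraically closed field of characteristic $0$, and recall the spaces $\mathcal C_n(A)$ from the introduction.

\begin{theorem} \label{rank-thm}
Let $A$ be a principally polarized abelian threefold over $\Omega$, let $\ell$ be a prime and let $\Pi\in\CH^3(A\times A)$ be a correspondence such that $\Pi^*$ is non-zero on global $3$-forms. There is $\delta>0$ such that
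\[ \dim_\Q\Pi_*\mathcal C_n(A)\geq\ell^{\delta n} \]
for all large $n$.
\end{theorem}

\begin{proof}
The polarized variety $A$ and the cycle $\Pi$ are defined over a finitely generated field $k$, and we may embed $\bar k$ into $\C$. The map $\Griff^2(A_{\bar k})\to\Griff^2(A_\Omega)$ is injective, because an algebraic equivalence over $\Omega$ can be spread out and specialized to a $\bar k$-point. So we may work over $\bar k$. Then $\Pi_*\mathcal C_n(A)$ is spanned by the $z(\Lambda)$ with $\Lambda\in\mathcal L$ of index at most $\ell^n$, and it is stable under $G_k$.

By Theorem \ref{moving-thm}, there is a constant $c_1$ such that, for $n$ large and $j:=\lfloor n/c_1\rfloor$, the element $\sigma_j^{2\ell^j}$ acts non-trivially on this space. Since $\rho_\ell(\sigma_j)$ lies in the pro-$\ell$ group $U$, some power $\sigma_j^{\ell^e}$ fixes all the lattices in question, and then $\sigma_j^{2\ell^e}$ acts trivially by \eqref{conj-eq}. Thus $\sigma_j^2$ induces an automorphism of order $\ell^i$ for some $i>j$. Its characteristic polynomial has rational coefficients, so it is divisible by the $\ell^i$-th cyclotomic polynomial. The dimension is therefore at least $\ell^j$.
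\end{proof}

\begin{corollary} \label{main-coro}
Let $A$ be an abelian threefold and let $X$ be a smooth projective variety of dimension $d$, both over $\Omega$.
\begin{enumerate}
\item $\Griff^2(A)$ has infinite rank.
\item If there is a surjective morphism $X\to A$ then $\Griff^i(X)$ has infinite rank for $2\leq i\leq d-1$.
\item If $d=3$, $X$ has a non-zero global $3$-form and there is a dominant rational map $A\dashrightarrow X$, then $\Griff^2(X)$ has infinite rank.
\end{enumerate}
\end{corollary}

\begin{proof}
Isogenies induce isomorphisms on Griffiths groups tensored with $\Q$, so in all three parts we may assume that $A$ is principally polarized. Part (1) is then Theorem \ref{rank-thm} with $\Pi$ the diagonal.

For (2), let $\pi$ be the morphism and let $h$ be an ample class on $X$. By the projection formula, the composite of $z\mapsto\pi^*z\cdot h^{i-2}$ and $w\mapsto\pi_*(w\cdot h^{d-1-i})$ is multiplication by a positive integer on $\Griff^2(A)$.

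For (3), let $\pi$ be the rational map, viewed as a correspondence via the closure of its graph, and take $\Pi:={}^t\pi\circ\pi$. The $3$-forms on $A$ are pulled back from $X$, so $\Pi^*$ acts on them as $\deg(\pi)$. Since $\Pi_*$ factors through $\Griff^2(X)$, the claim follows from Theorem \ref{rank-thm}.
\end{proof}

\begin{remark}
By \eqref{conj-eq}, the classes $z(\Lambda)$ are invariant under the absolute Galois group of the maximal multiquadratic extension of $k(A[\ell^\infty])$. Taking $\ell=2$, we see that the invariants of $\Griff^2(A_{\bar k})$ already have infinite rank over a pro-$2$ extension of $k(A[2])$.
\end{remark}

\section{Further questions}

Part (2) of Corollary \ref{main-coro} applies to every abelian variety with an abelian subvariety of dimension $3$, for instance to every product of at least three elliptic curves. It does not apply to simple abelian varieties of larger dimension. Our construction needs Jacobians to fill an open region near a cusp, and this fails in dimension at least $4$.

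\begin{question}
Does $\Griff^2(A)$ have infinite rank for every abelian variety $A$ of dimension at least $4$ over $\bar\Q$?
\end{question}

Moreover, the torus $J_\tr$ is divisible, so our argument gives no information on the divisibility of the classes $z(\Lambda)$. In particular, it does not settle the analogue of the theorem of \cite{Tot} for individual threefolds.

\begin{question}
Is $\CH^2(A)/p$ infinite for every abelian threefold $A$ over $\bar\Q$ and every prime $p$?
\end{question}

\end{document}
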